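\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\title{Nearly Tight Bounds for Learning Mixtures of \\ Multinomial Logits with Non-Adaptive Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
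\maketitle

\begin{abstract}
We study mixtures of $k$ multinomial logit models on $n$ items, accessed by offering a slate of items and observing one choice.
For every fixed $k$, we give a polynomial-time algorithm that learns the choice distribution of every slate to total variation distance $\eps$, with no assumption on the mixture.
It makes $O(n^{4k-1}/\eps^2)$ non-adaptive queries, and we show that $\Omega_k(n^{4k-2}/\eps^2)$ are necessary.
For predicting one choice probability, and for testing whether two mixtures are equivalent, we show that the non-adaptive query complexity is $\tilde\Theta_k(n^{4k-2}/\eps^2)$.
\end{abstract}

\section{Introduction}

Predicting what a person will pick from a list of options is a basic problem in statistics and economics.
Its standard model is the \emph{multinomial logit} (MNL), which goes back to Bradley and Terry~\cite{BT52}, Luce~\cite{Luce59}, McFadden~\cite{McF74}, and Plackett~\cite{Pla75}.
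Each of $n$ items has a positive weight.
A user who is offered a \emph{slate} $S\subseteq[n]$ picks an item of $S$ with probability proportional to its weight.
Offering a slate is thus the same as making a \emph{conditional sampling} query, as introduced in distribution testing by Canonne, Ron, and Servedio~\cite{CRS15} and Chakraborty, Fischer, Goldhirsh, and Matsliah~\cite{CFGM16}.

Learning a single MNL is well understood.
When the weights are within a bounded factor of one another, they can be estimated at near-optimal rates (see, e.g.,~\cite{HOX14,NOS17}).
For arbitrary weights, a natural goal is to predict the choice distribution of \emph{every} slate to total variation distance $\eps$.
Chierichetti, Giacchini, Kumar, Lattanzi, Panconesi, Tani, and Tomkins~\cite{CGK26} achieve this with $O(n\log n/\eps^3)$ adaptive queries, or with $\tilde O(n^2/\eps^3)$ non-adaptive queries, and prove that the exponents of $n$ are optimal.

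However, one MNL describes a population poorly, since different users have different tastes.
The usual remedy is a \emph{mixture} of $k$ MNLs, also called a mixed logit: each user belongs to one of $k$ hidden types, and each type has its own weights.
McFadden and Train~\cite{MT00} showed that such mixtures approximate every random utility model as $k$ grows.

Much less is known about learning mixtures.
Algorithms for general $k$ require the components to be well separated or incoherent~\cite{AOSV14,OS14,NZ23}.
Chierichetti, Kumar, and Tomkins~\cite{CKT18} gave a polynomial-time algorithm that recovers an \emph{equal} mixture of \emph{two} MNLs from its exact choice probabilities, and left more general mixtures open.
Tang~\cite{Tang20} treated unequal mixtures of two MNLs, outside an exceptional set of parameters.
Without assumptions, one can fall back on results for arbitrary random utility models.
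There, Chierichetti, Giacchini, Kumar, Panconesi, and Tomkins~\cite{CGK24} showed that slates of size $\Theta(\sqrt n)$ are necessary and sufficient for constant error, which leads to $2^{\tilde O(\sqrt n)}$ queries.
This leaves a basic question: for fixed $k$, can an arbitrary mixture of $k$ MNLs be learned in polynomial time?
To our knowledge, even a polynomial bound on the number of queries was not known for any $k\ge3$.

Our approach comes from testing with non-adaptive conditional samples.
Kamath and Tzamos~\cite{KT19} showed that a difference between two distributions is visible on a random subset of the domain.
Kamath~\cite{Kam26} recently made this analysis tight, by lower bounding the expectation of a chi-squared-like discrepancy on the random subset.
We extend his argument from one weight vector to $k$ of them.

\section{Results and Discussion}

We answer the question above positively, and determine the non-adaptive query complexity up to a factor of $n$.
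Call a mixture of $k$ MNLs a \emph{$k$-mixture}, and write $P_S$ for its choice distribution on the slate $S$.
Throughout, $k\ge1$, $n\ge\max\{4,2k\}$, and $0<\eps\le1/2$.
A subscript $k$ in asymptotic notation hides factors that depend only on $k$.

\begin{theorem}\label{thm:learn}
There is an algorithm that makes $O(n^{4k-1}/\eps^2)$ non-adaptive queries to an unknown $k$-mixture $P$, on slates of size at most $2k$, and returns a predictor $\hat P$ such that, with probability at least $2/3$,
\[
\dtv(\hat P_S,P_S)\le\eps\qquad\text{for every slate } S.
\]
Building the predictor, and evaluating it on any slate, take time $n^{O(k)}\operatorname{poly}(1/\eps)$.
If $\eps\le2^{-12k}$, then every non-adaptive algorithm with this guarantee makes $\Omega_k(n^{4k-2}/\eps^2)$ queries, whatever slates it uses.
\end{theorem}

For two closely related tasks our bounds match up to logarithmic factors.
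In \emph{prediction}, the algorithm makes its queries, is then told a slate $S$ and a set $E\subseteq S$, and must estimate $P_S(E)$ to within $\eps$.
In \emph{equivalence testing}, it queries two unknown $k$-mixtures $P$ and $Q$, and must decide whether $P_S=Q_S$ for all $S$ or $\dtv(P_S,Q_S)\ge\eps$ for some $S$.
In both tasks it must succeed with probability at least $2/3$.

\begin{theorem}\label{thm:tight}
Prediction can be solved with $O(kn^{4k-2}\log n/\eps^2)$ non-adaptive queries, and equivalence testing with $O(k^3n^{4k-2}\log^2(n/\eps)/\eps^2)$.
Both algorithms use slates of size at most $2k$ and run in time $n^{O(k)}\operatorname{poly}(1/\eps)$.
If $\eps\le2^{-12k}$, then each task requires $\Omega_k(n^{4k-2}/\eps^2)$ non-adaptive queries.
\end{theorem}

In applications slates are usually short.
In that case, even adaptive algorithms need an exponent of about $4k$, and our slate size cannot be reduced.

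\begin{theorem}\label{thm:small}
If $\eps\le2^{-12k}$, then any adaptive algorithm for one of the three tasks that uses slates of size at most $\ell$ makes $\Omega_k\big((n/\ell)^{4k-3}/\eps^2\big)$ queries.
If $\ell<2k$ and $\eps$ is below a constant depending on $k$, then no number of queries suffices.
\end{theorem}

Table~\ref{tab:results} compares these results with earlier work.

\begin{table}[ht]
\centering
\footnotesize
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}llll@{}}
\toprule
Components & Assumptions & Cost & Reference\\
\midrule
$k=1$ & none & $\tilde O(n^2/\eps^3)$ non-adaptive queries & \cite{CGK26}\\
$k=2$ & equal mixing weights, exact probabilities & polynomial time & \cite{CKT18}\\
$k=2$ & generic parameters, exact probabilities & polynomial time & \cite{Tang20}\\
any $k$ & incoherent components, bounded weight ratios & polynomial time & \cite{OS14}\\
any $k$ & none & $2^{\tilde O(\sqrt n)}$ queries for constant $\eps$ & \cite{CGK24}\\
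\midrule
any $k$ & none & $O(n^{4k-1}/\eps^2)$ queries, $n^{O(k)}\operatorname{poly}(1/\eps)$ time & \textbf{This work}\\
 & & $\Omega_k(n^{4k-2}/\eps^2)$ non-adaptive queries & \textbf{This work}\\
\bottomrule
\end{tabular}
\caption{Learning mixtures of $k$ MNLs. The rows with assumptions recover the parameters. The other rows predict choice probabilities.}
\label{tab:results}
\end{table}

Without assumptions, the parameters of a mixture cannot be recovered from samples: a component may be rare, or the ratio of two weights may be too large to measure.
This is why we follow~\cite{CGK26} and ask for the choice distributions.
The predictor of Theorem~\ref{thm:learn} is not itself a $k$-mixture.
With the same queries one can also output a $k$-mixture that is $2\eps$-close to $P$ on every slate, by choosing any $k$-mixture that is $\eps$-close to $\hat P$ on every slate.
We do not know how to carry out this last step in polynomial time.

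Two further questions remain.
One is the factor of $n$ between the bounds in Theorem~\ref{thm:learn}.
For $k=1$, the lower bound has the correct exponent~\cite{CGK26}.
The other concerns algorithms that are adaptive \emph{and} use long slates.
Our lower bounds do not constrain them, and they might achieve an exponent of $n$ that does not grow with $k$.

\subsection{Techniques}

\paragraph{Upper Bound.}
The starting point is the central calculation of Kamath~\cite{Kam26}.
For two distributions $p$ and $q$ and a set $T\ni i$, the difference $p_T(i)-q_T(i)$ is a ratio, and is awkward to average over a random $T$.
After multiplication by $p(T)q(T)$, it becomes \emph{linear} in the indicators of the other members of $T$, so its mean is easy to compute.
Cauchy--Schwarz and a moment bound then turn this mean into a large expected \emph{relative} discrepancy, in the sense of Falahatgar, Jafarpour, Orlitsky, Pichapati, and Suresh (FJOPS)~\cite{FJOPS15}.

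That argument sorts the domain by weight and matches the sampling rate to the weight of $i$.
A mixture has $k$ unrelated orders, and the slate we care about may consist of items that are light in all of them.
We keep the step of clearing denominators, which now yields a polynomial of degree $2k$ in the indicators (Lemma~\ref{lem:clear}).
Instead of looking for one good size for $T$, we use all sizes up to $2k$ and extrapolate to the target slate.
A second-moment calculation then bounds the expected relative discrepancy of a small random slate (Lemma~\ref{lem:discrepancy}).
Measuring relative error rather than absolute error saves a factor of $n$, which makes the bound tight.
As in~\cite{Kam26}, Levin's work-investment strategy converts the expectation into a tester.

For learning there is an additional obstacle: the denominator to be cleared depends on the unknown weights.
We observe that its coefficients form a probability distribution over sets of at most $k$ items.
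We then let a linear program search over \emph{all} such distributions.
The program may find a wrong denominator, but a symmetry of its constraints forces its prediction to be right (Lemma~\ref{lem:stable}).
This is a noise-tolerant relative of the cross-multiplication argument behind Berlekamp--Welch decoding~\cite{WB86}.
Polynomial extrapolation from small slates was used for random utility models in~\cite{CGK24}, and goes back to approximate inclusion--exclusion~\cite{LN90}.
There the polynomial is an approximation of degree about $\sqrt n$, while ours is exact and has degree $2k$.

\paragraph{Lower Bound.}
The hard instance has one special item and about $n/2$ light items, whose total weight is comparable to that of the special item.
The components differ only in this total weight.
We build two $k$-mixtures in which its first $2k-2$ moments agree.
A slate with the special item and $r$ light items then carries only $O_k\big(\eps^2(r/n)^{4k-3}\big)$ information.
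Moment matching is standard for finite mixtures~\cite{HK18,WY20}, and Zhao, Piech, and Xia~\cite{ZPX16} used a special item among identical ones to prove non-identifiability.

To rule out long slates, we hide the instance on a random support, as in~\cite{ACK15,Kam26}, and make all other items extremely heavy.
A fixed slate of size $r+1$ contains the special item and avoids the heavy ones with probability at most $(r+1)2^{-r}/n$.
The product of the two bounds is $O_k(\eps^2/n^{4k-2})$ for every $r$.

\subsection*{AI Disclosure}
An AI model developed the results and wrote this paper.
Statements about what was previously known are made to the best of its knowledge.

\section{Preliminaries}

A \emph{slate} is a nonempty subset of $[n]$.
For a vector $x$ and a set $E$, we write $x(E)=\sum_{i\in E}x_i$.

\begin{definition}
A \emph{$k$-mixture} $P$ consists of mixing weights $\lambda_1,\dots,\lambda_k\ge0$ that sum to $1$, and weight vectors $w^1,\dots,w^k\in\mathbb R_{>0}^n$.
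A \emph{query} names a slate $T$ and returns an independent sample from the distribution
\[
P_T(i)=\ind_{\{i\in T\}}\sum_{c=1}^k\lambda_c\frac{w^c_i}{w^c(T)} .
\]
An algorithm is \emph{non-adaptive} if it fixes all its queries before it sees any answer.
\end{definition}

We set $P_\emptyset=0$, and we use $\dtv(p,q)=\frac12\|p-q\|_1$.

\begin{definition}
For $A\subseteq S$, let $z_A(T)=\ind_{\{A\subseteq T\}}$.
A function on the subsets of $S$ has \emph{degree at most $d$} if it is a linear combination of functions $z_A$ with $|A|\le d$.
\end{definition}

Since $z_Az_{A'}=z_{A\cup A'}$, the degree of a product is at most the sum of the degrees.

\subsection{Useful Tools from Previous Work}

\paragraph{Extrapolation from small sets.}
Given a slate $S$ of size $s$, define
\begin{equation}\label{eq:gamma}
\gamma_t=\sum_{r=0}^{2k-t}(-1)^r\binom{s-t}{r}\qquad\text{for }0\le t\le\min\{s,2k\}.
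\end{equation}
We suppress the dependence on $s$ and $k$.
The next lemma is a standard form of inclusion--exclusion.

\begin{lemma}\label{lem:extrap}
We have $|\gamma_t|\le e\,s^{2k-t}$.
If $f$ has degree at most $2k$ on the subsets of $S$, then
\[
f(S)=\sum_{T\subseteq S,\ |T|\le2k}\gamma_{|T|}\,f(T).
\]
\end{lemma}
\begin{proof}
The first claim holds because $\binom{s-t}{r}\le s^{2k-t}/r!$ for $r\le 2k-t$.
For the second, write $f=\sum_{|A|\le2k}f_Az_A$, so that $f(S)=\sum_{|A|\le 2k}f_A$.
M\"obius inversion gives $f_A=\sum_{T\subseteq A}(-1)^{|A\setminus T|}f(T)$.
A set $T$ of size $t$ lies in $\binom{s-t}{r}$ sets $A$ of size $t+r$, so the total coefficient of $f(T)$ is $\gamma_t$.
\end{proof}

\paragraph{A test for relative discrepancy.}
We use the following test of FJOPS, in the fixed-budget form described in~\cite{Kam26}.
Here and below, $0/0=0$.

\begin{lemma}[Lemma 1 of~\cite{FJOPS15}]\label{lem:test}
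Let $0<\tau,\delta\le1$.
There is a test that takes $O(\log(2/\delta)/\tau)$ samples from each of $\Ber(u)$ and $\Ber(v)$ and, with probability at least $1-\delta$, answers \texttt{same} if $u=v$ and answers \texttt{diff} if
\[
\frac{(u-v)^2}{(u+v)(2-u-v)}\ge\tau .
\]
\end{lemma}

\paragraph{Bernstein's inequality.}
If independent mean-zero variables $X_j$ satisfy $|X_j|\le K$ and $\sum_j\operatorname{Var}(X_j)\le V$, then $\Prob[|\sum_jX_j|>x]\le2\exp\big(-x^2/(2V+2Kx/3)\big)$; see~\cite{BLM13}.

\section{The Algorithm}\label{sec:alg}

Algorithm~\ref{alg:main} has two phases.
The first queries every slate of size at most $2k$ and stores the empirical distributions.
The second answers a request for a slate $S$ by solving a linear program, and makes no further queries.
Let $\cU_S$ be the family of nonempty subsets of $S$ of size at most $k$, so that $|\cU_S|\le n^k$.

The algorithm has a budget $N$ and a seminorm $\|\cdot\|$ on $\mathbb R^S$ as parameters.
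We use the following settings.
\begin{align*}
\text{Learning:}&\quad N=500\,n^{4k-1}/\eps^2, &\|x\|&=\|x\|_1.\\
\text{Prediction of $P_S(E)$:}&\quad N=168\,n^{4k-2}\ln(6n^k)/\eps^2, &\|x\|&=|x(E)|.
\end{align*}

\begin{algorithm}[ht]
\caption{Learning a $k$-mixture with non-adaptive queries}\label{alg:main}
\begin{algorithmic}[1]
\Function{Collect}{$N$}
\For{$t=2,\dots,2k$ and each slate $T$ of size $t$}
\State Query $T$ exactly $m_t=\lceil N/n^t\rceil$ times, and let $\tilde P_T$ be the empirical distribution.
\EndFor
\State For each singleton $T$, let $\tilde P_T$ be the point mass on $T$.
\EndFunction
\Function{Predict}{$S$}
\State For all $U,U'\in\cU_S$, compute the vector
\[
M(U,U')=\sum_{T:\ U\cup U'\subseteq T\subseteq S,\ |T|\le2k}\gamma_{|T|}\,\tilde P_T\ \in\ \mathbb R^S .
\]
\State Find a distribution $b$ on $\cU_S$ and a distribution $v$ on $S$ that minimize \label{ln:lp}
\[
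\max_{U\in\cU_S}\Big\|\sum_{U'\in\cU_S}b_{U'}\,M(U,U')-v\Big\| .
\]
\State \Return $\hat P_S=v$.
\EndFunction
\end{algorithmic}
\end{algorithm}

The number of queries is
\[
\sum_{t=2}^{2k}\binom nt m_t\le\sum_{t\ge2}\frac N{t!}+n^{2k}\le2N .
\]
For either seminorm, Line~\ref{ln:lp} is a linear program with $n^{O(k)}$ variables and constraints.
Its coefficients are rational numbers with $\operatorname{poly}(k,\log n,\log N)$ bits, so it can be solved in time $n^{O(k)}\operatorname{polylog}(1/\eps)$~\cite{Kha79}.
The running time does not depend on the magnitudes of the true weights.

\section{Analysis of Algorithm~\ref{alg:main}}\label{sec:analysis}

Fix a slate $S$ of size $s$.
Rescaling a weight vector does not change the mixture, so in the analysis of $S$ we may assume that $w^c(S)=1$ for all $c$.
For $T\subseteq S$ and $U\in\cU_S$, define
\[
B(T)=\prod_{c=1}^kw^c(T),
\qquad
Z_{S,U}=\sum_{T:\ U\subseteq T\subseteq S,\ |T|\le2k}\gamma_{|T|}\,B(T)\,(\tilde P_T-P_T).
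\]
The function $B$ is the common denominator of the mixture.
The vector $Z_{S,U}$ is the sampling noise after we clear this denominator and extrapolate.
The algorithm knows neither of them.
The analysis rests on two lemmas, which say that this noise controls the error and that it is small.

\begin{lemma}\label{lem:stable}
For any seminorm, the output satisfies $\|\hat P_S-P_S\|\le2\max_{U\in\cU_S}\|Z_{S,U}\|$.
\end{lemma}

\begin{lemma}\label{lem:noise}
For all $E\subseteq S$, $U\in\cU_S$, and $0<x\le1$,
\[
\Prob\big[|Z_{S,U}(E)|>x\big]\le2\exp\Big(-\frac{Nx^2}{42\,n^{4k-2}}\Big).
\]
\end{lemma}

We first deduce the upper bounds for learning and prediction, using Lemma~\ref{lem:noise} with $x=\eps/2$.

For learning, there are at most $5^n$ triples $(S,E,U)$ with $E,U\subseteq S$.
By a union bound, all of them satisfy $|Z_{S,U}(E)|\le\eps/2$, except with probability
\[
2\cdot5^n\,e^{-500n/168}\le2e^{-n}<1/3 .
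\]
The entries of $Z_{S,U}$ sum to zero, so $\|Z_{S,U}\|_1=2\max_E|Z_{S,U}(E)|\le\eps$.
Lemma~\ref{lem:stable} then gives $\dtv(\hat P_S,P_S)\le\eps$ for every $S$.
This proves the upper bound in Theorem~\ref{thm:learn}.

For prediction, $S$ and $E$ are fixed, and the union bound runs over at most $n^k$ sets $U$.
It fails with probability at most $2n^k/(6n^k)=1/3$.
Otherwise Lemma~\ref{lem:stable} gives $|\hat P_S(E)-P_S(E)|\le\eps$.
This proves the first upper bound in Theorem~\ref{thm:tight}.

We prove the two lemmas in Sections~\ref{sec:stable} and~\ref{sec:noise}, after recording the structure that both use.

\subsection{Clearing Denominators}

\begin{lemma}\label{lem:clear}
The following statements hold on the subsets $T$ of $S$.
\begin{enumerate}
\item[(a)] There is a probability distribution $b^*$ on $\cU_S$ with $B=\sum_Ub^*_Uz_U$. In particular, $B$ has degree at most $k$, takes values in $[0,1]$, and satisfies $B(S)=1$.
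\item[(b)] For each $i\in S$, the function $T\mapsto B(T)P_T(i)$ has degree at most $k$.
\item[(c)] For each $i\in S$, we have $B(T)P_T(i)\le P_S(i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $w^c$ is a probability distribution on $S$.
Draw one item from each, independently, and let $b^*_U$ be the probability that the set of items drawn is $U$.
Then $B(T)$ is the probability that this set lies in $T$, which gives (a).

Next,
\[
B(T)P_T(i)=z_{\{i\}}(T)\sum_{c=1}^k\lambda_cw^c_i\prod_{c'\ne c}w^{c'}(T).
\]
Each $w^{c'}(T)=\sum_{j\in S}w^{c'}_jz_{\{j\}}(T)$ has degree at most one, which gives (b).
Each is also at most $1$, so the right side is at most $\sum_c\lambda_cw^c_i=P_S(i)$, which gives (c).
\end{proof}

\subsection{Stability of the Linear Program}\label{sec:stable}

We show that the true denominator is a good solution of the program, and then play it against the solution that the algorithm finds.

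\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Fix $U\in\cU_S$ and $i\in S$.
By Lemma~\ref{lem:clear}, the function $T\mapsto z_U(T)B(T)P_T(i)$ has degree at most $2k$, and its value at $S$ is $P_S(i)$.
Applying Lemma~\ref{lem:extrap} to each coordinate $i$ gives
\[
\sum_{T:\ U\subseteq T\subseteq S,\ |T|\le2k}\gamma_{|T|}\,B(T)\,P_T=P_S .
\]
By the definition of $M$ and Lemma~\ref{lem:clear}(a),
\begin{equation}\label{eq:equalize}
\sum_{U'}b^*_{U'}M(U,U')
=\sum_{T:\ U\subseteq T\subseteq S,\ |T|\le2k}\gamma_{|T|}\,B(T)\,\tilde P_T
=P_S+Z_{S,U}.
\end{equation}
Let $\zeta=\max_U\|Z_{S,U}\|$.
By~\eqref{eq:equalize}, the pair $(b^*,P_S)$ has objective value $\zeta$ in Line~\ref{ln:lp}.
Hence the minimizer $(b,v)$ satisfies
\begin{equation}\label{eq:feasible}
\Big\|\sum_{U'}b_{U'}M(U,U')-v\Big\|\le\zeta\qquad\text{for every }U\in\cU_S.
\end{equation}

Consider the vector
\[
y=\sum_{U,U'}b^*_U\,b_{U'}\,M(U,U').
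\]
Averaging~\eqref{eq:feasible} over $U\sim b^*$ gives $\|y-v\|\le\zeta$.
On the other hand, $M(U,U')=M(U',U)$.
Summing over $U$ first and using~\eqref{eq:equalize}, we get $y=P_S+\sum_{U'}b_{U'}Z_{S,U'}$, and so $\|y-P_S\|\le\zeta$.
The triangle inequality finishes the proof.
\end{proof}

If the exact distributions $P_T$ are used in place of $\tilde P_T$, then $\zeta=0$.
Thus the slates of size at most $2k$ determine all choice probabilities of a $k$-mixture, and the program computes them exactly.

\subsection{Variance after Extrapolation}\label{sec:noise}

Every slate that contributes to $Z_{S,U}$ contains a common item $h$.
Its answer varies only to the extent that some \emph{other} item can be chosen.
Once the denominator is cleared, the probability of this is small on average.

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Put $\sigma^2=n^{4k-2}/N$, and fix $h\in U$.
Singletons contribute nothing to $Z_{S,U}$.
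So $Z_{S,U}(E)$ is a sum of independent mean-zero terms, one for each query to a slate $T$ with $U\subseteq T\subseteq S$.
If $|T|=t$ and the answer is $X\sim P_T$, then the term is
\[
\frac{\gamma_tB(T)}{m_t}\big(\ind_{\{X\in E\}}-P_T(E)\big).
\]
Its absolute value is at most $e\,s^{2k-t}n^t/N\le e\,n^{2k}/N\le e\sigma^2$, since $2k\le4k-2$.

The indicator $\ind_{\{X\in E\}}$ equals the constant $\ind_{\{h\in E\}}$ whenever $X=h$.
Its variance is therefore at most $P_T(T\setminus\{h\})$.
By $B(T)\le1$ and Lemma~\ref{lem:clear}(c),
\[
B(T)^2\operatorname{Var}\big(\ind_{\{X\in E\}}\big)\le B(T)\,P_T(T\setminus\{h\})\le P_S(T\setminus\{h\}).
\]
Each $j\in S\setminus\{h\}$ belongs to $\binom{s-2}{t-2}$ of the $t$-subsets of $S$ that contain $h$.
Hence
\[
\sum_{T:\ h\in T\subseteq S,\ |T|=t}P_S(T\setminus\{h\})\le\binom{s-2}{t-2}\le\frac{s^{t-2}}{(t-2)!}.
\]
Each slate of size $t$ is queried $m_t\ge N/n^t$ times.
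Summing over $2\le t\le\min\{s,2k\}$, we obtain
\[
\operatorname{Var}\big(Z_{S,U}(E)\big)
\le\sum_t e^2s^{4k-2t}\cdot\frac{n^t}N\cdot\frac{s^{t-2}}{(t-2)!}
=\frac{e^2}N\sum_t\frac{s^{4k-2-t}\,n^t}{(t-2)!}
\le e^3\sigma^2 .
\]
The last step uses $s\le n$ and $t\le4k-2$.
The lemma follows from Bernstein's inequality, because $x\le1$ and $2e^3+2e/3<42$.
\end{proof}

\section{Equivalence Testing}\label{sec:test}

The learner pays an extra factor of $n$ for a union bound over slates.
A tester can avoid this cost, since it only needs to find one small slate on which the mixtures differ.
Following~\cite{Kam26}, we measure the discrepancy of a slate $T$ by
\[
\F(T)=\max_{i\in T}\frac{(P_T(i)-Q_T(i))^2}{(P_T(i)+Q_T(i))(2-P_T(i)-Q_T(i))}\ \in[0,1].
\]
Let $\nu$ be the distribution that picks $t$ uniformly from $\{2,\dots,2k\}$, and then picks a uniformly random $t$-subset of $[n]$.

\subsection{Expected Discrepancy of a Random Slate}

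\begin{lemma}\label{lem:discrepancy}
For all $k$-mixtures $P,Q$ and every slate $S$,
\[
\E_{T\sim\nu}[\F(T)]\ge\frac{\dtv(P_S,Q_S)^2}{41k\,n^{4k-2}} .
\]
\end{lemma}
\begin{proof}
Let $s=|S|$, and normalize all $2k$ weight vectors to have mass $1$ on $S$.
Let $B$ and $B'$ be the denominators of $P$ and $Q$, and put $W=BB'$.
By Lemma~\ref{lem:clear}, each coordinate of $T\mapsto W(T)(P_T-Q_T)$ has degree at most $2k$.
This function vanishes when $|T|\le1$, and it equals $P_S-Q_S$ at $S$.
Lemma~\ref{lem:extrap} gives
\begin{equation}\label{eq:expand}
\|P_S-Q_S\|_1\le\sum_{t=2}^{\min\{s,2k\}}e\,s^{2k-t}\,Y_t,
\qquad
Y_t=\sum_{T\subseteq S,\ |T|=t}\ \sum_{i\in T}W(T)\,|P_T(i)-Q_T(i)| .
\end{equation}

Let $u=P_S+Q_S$, so that $u(S)=2$.
Lemma~\ref{lem:clear}(c) and $B,B'\le1$ give $W(T)(P_T(j)+Q_T(j))\le u_j$ for each $j$.
Also, $2-P_T(i)-Q_T(i)$ is the sum of $P_T(j)+Q_T(j)$ over $j\in T\setminus\{i\}$.
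The definition of $\F$ therefore yields the pointwise bound
\[
W(T)^2\,(P_T(i)-Q_T(i))^2\le\F(T)\,u_i\,u(T\setminus\{i\}).
\]
Let $\mu_t$ be the mean of $\F$ over all $t$-subsets of $[n]$.
Summing over the pairs $(T,i)$ that occur in $Y_t$, we have
\[
\sum_{T,i}\F(T)\le t\binom nt\mu_t\le\frac{n^t\mu_t}{(t-2)!},
\qquad
\sum_{T,i}u_i\,u(T\setminus\{i\})=\binom{s-2}{t-2}\sum_{i\ne j}u_iu_j\le\frac{4s^{t-2}}{(t-2)!}.
\]
By Cauchy--Schwarz,
\[
s^{2k-t}\,Y_t\le\frac{2\sqrt{s^{4k-2-t}\,n^t\,\mu_t}}{(t-2)!}\le\frac{2n^{2k-1}\sqrt{\mu_t}}{(t-2)!}.
\]
We substitute this into~\eqref{eq:expand} and apply Cauchy--Schwarz again, using $\sum_{j\ge0}(j!)^{-2}\le e$:
\[
\dtv(P_S,Q_S)^2\le e^2n^{4k-2}\Big(\sum_{t=2}^{2k}\frac{\sqrt{\mu_t}}{(t-2)!}\Big)^2
\le e^3n^{4k-2}\sum_{t=2}^{2k}\mu_t .
\]
Finally, $\sum_t\mu_t=(2k-1)\,\E_\nu[\F]$ and $2e^3<41$.
\end{proof}

\subsection{From Expected Discrepancy to a Tester}

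The remaining step is Levin's work-investment strategy~\cite{Gol14,BRY14}, which we apply as in~\cite{Kam26}.

\begin{proof}[Proof of the testing upper bound in Theorem~\ref{thm:tight}]
Let $\eta=\eps^2/(82k\,n^{4k-2})$ and $\delta=\eta/(320k)$.
For each threshold $\tau\in\{1,\frac12,\frac14,\dots\}$ with $\tau\ge\eta/2$, the tester draws $\lceil6\tau/\eta\rceil\le8\tau/\eta$ independent slates from $\nu$.
It queries both mixtures $O(\log(1/\delta)/\tau)$ times on each of these slates $T$.
For each $i\in T$, it runs the test of Lemma~\ref{lem:test} on the indicators that $i$ was chosen.
It rejects if any test answers \texttt{diff}.

All queries are fixed in advance.
There are $O(\log(1/\eta))$ thresholds, and each uses $O(\log(1/\delta)/\eta)$ queries.
The total is $O(k^3n^{4k-2}\log^2(n/\eps)/\eps^2)$.
There are at most $16/\eta$ slates and at most $32k/\eta$ tests, so with probability at least $9/10$ no test errs.
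In particular, if $P_T=Q_T$ for all $T$, the tester accepts with probability at least $9/10$.

Now suppose that $\dtv(P_S,Q_S)\ge\eps$ for some $S$.
Lemma~\ref{lem:discrepancy} gives $\E_\nu[\F]\ge2\eta$.
Whenever $\F(T)\ge\eta$, one of the thresholds lies in $(\F(T)/2,\F(T)]$.
Hence
\[
\sum_\tau\tau\,\Prob_\nu[\F\ge\tau]\ge\tfrac12\,\E_\nu\big[\F\,\ind_{\{\F\ge\eta\}}\big]\ge\eta/2 .
\]
The probability that no sampled slate reaches its own threshold is at most
\[
\exp\Big(-\frac6\eta\sum_\tau\tau\,\Prob_\nu[\F\ge\tau]\Big)\le e^{-3}<\frac1{10}.
\]
So the tester rejects with probability at least $4/5$.
\end{proof}

\section{Lower Bound}\label{sec:lb}

One construction gives all the query lower bounds.
We describe it in Section~\ref{sec:hard}.
In Section~\ref{sec:fixed} we bound the information in one answer when the roles of the items are fixed.
In Section~\ref{sec:avg} we average over the roles, and in Section~\ref{sec:finish} we complete the proof.
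Throughout this section, $\eps\le2^{-12k}$ and $d=2k-1$.

\subsection{The Hard Input Distribution}\label{sec:hard}

Let $g=2^{6k}\eps$, and define $\kappa>0$ by $2^{1-d}\,d!\,\kappa^d=g$.
Since
\[
g\le2^{-6k}\le2^{1-d}e^{-d}\le2^{1-d}\,d!/d^d,
\]
we have $\kappa\le1/d$.
Thus the $2k$ points $x_c=1+c\kappa$, for $c=0,\dots,d$, lie in $[1,2]$.

Choose a \emph{special} item $a\in[n]$ uniformly at random.
Then choose a set $D\subseteq[n]\setminus\{a\}$ of $\lfloor(n-1)/2\rfloor$ \emph{light} items uniformly at random.
Note that $n/4\le|D|\le n/2$.
The remaining items are \emph{heavy}.
With $\Lambda=24\,n^{4k-2}/g^2$, define weight vectors $w^0,\dots,w^d$ by
\[
w^c_i=\begin{cases}1,&i=a,\\ x_c/n,&i\in D,\\ \Lambda,&\text{otherwise.}\end{cases}
\]
Give $w^c$ the mixing weight $2^{1-d}\binom dc$.
Let $P$ consist of the components with $c$ even, and let $Q$ consist of those with $c$ odd.
Each has $k$ components, and its mixing weights sum to $1$.

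\subsection{Comparing Answers on a Fixed Instance}\label{sec:fixed}

\begin{lemma}\label{lem:fixed}
Fix $a$ and $D$, and let $S=\{a\}\cup D$.
Then $P_S(a)-Q_S(a)\ge4\eps$.
Moreover, for every slate $T$,
\[
\KL(P_T\,\|\,Q_T)\le
\begin{cases}
4g^2(r/n)^{4k-3},&\text{if $T$ consists of $a$ and $r$ light items},\\
g^2/n^{4k-2},&\text{otherwise.}
\end{cases}
\]
\end{lemma}
\begin{proof}
For $y>0$ and $\beta\ge0$, induction on $d$ gives the identity
\[
\sum_{c=0}^d(-1)^c\binom dc\frac1{y+c\beta}=\frac{d!\,\beta^d}{\prod_{c=0}^d(y+c\beta)} .
\]
Suppose that $T$ consists of $a$ and $r$ light items.
The case $r=0$ is trivial, so let $r\ge1$ and $\theta=r/n\le1/2$.
Component $c$ chooses $a$ with probability $1/(1+\theta x_c)$.
Taking $y=1+\theta$ and $\beta=\theta\kappa$, we find
\[
P_T(a)-Q_T(a)=\frac{g\,\theta^d}{\prod_{c=0}^d(1+\theta x_c)}\ \in\ \big[2^{-2k}g\,\theta^d,\ g\,\theta^d\big].
\]
For $T=S$ we have $\theta\ge1/4$, so the difference is at least $2^{-2k}4^{-d}g=4\eps$.

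Given that $a$ is not chosen, the answer is uniform on $T\cap D$ under both mixtures.
So the divergence is that between $\Ber(u)$ and $\Ber(v)$, where $u=1-P_T(a)$ and $v=1-Q_T(a)$.
Every component chooses a light item with probability $\theta x_c/(1+\theta x_c)\in[\theta/2,1/2]$.
Bounding KL divergence by $\chi^2$ divergence, we get
\[
\KL(P_T\,\|\,Q_T)\le\frac{(u-v)^2}{v(1-v)}\le4g^2\theta^{2d-1}=4g^2\theta^{4k-3}.
\]

Now consider the other slates.
If $T\subseteq D$, then both mixtures are uniform on $T$.
Otherwise $T$ contains a heavy item.
In every component, the items that are not heavy have total weight at most $2$.
So $P_T$ and $Q_T$ are both within total variation distance $2/\Lambda$ of the uniform distribution on the heavy items of $T$, and $\|P_T-Q_T\|_1\le8/\Lambda$.
Each weight varies by a factor of at most $2$ between components, so $P_T(i)\le4Q_T(i)$ and hence $|P_T(i)-Q_T(i)|\le3Q_T(i)$.
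It follows that
\[
\KL(P_T\,\|\,Q_T)\le\sum_{i\in T}\frac{(P_T(i)-Q_T(i))^2}{Q_T(i)}\le3\|P_T-Q_T\|_1\le\frac{24}\Lambda=\frac{g^2}{n^{4k-2}}.\qedhere
\]
\end{proof}

\subsection{Averaging over the Hidden Items}\label{sec:avg}

A short slate reveals little because the moments match.
A long slate reveals little because it almost surely contains a heavy item.

\begin{lemma}\label{lem:avg}
There is a constant $C_k$ such that every fixed slate $T$ satisfies
\[
\E_{a,D}\big[\KL(P_T\,\|\,Q_T)\big]\le\frac{C_k\,\eps^2}{n^{4k-2}} .
\]
\end{lemma}
\begin{proof}
Let $|T|=r+1$.
We have $a\in T$ with probability $(r+1)/n$.
Given $a$, the other $r$ items are all light with probability at most $(|D|/(n-1))^r\le2^{-r}$.
By Lemma~\ref{lem:fixed}, the expectation is at most
\[
\frac{g^2}{n^{4k-2}}\Big(1+4(r+1)\,r^{4k-3}\,2^{-r}\Big).
\]
The factor in parentheses is bounded over $r\ge0$ by a function of $k$, and $g^2=2^{12k}\eps^2$.
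\end{proof}

\subsection{Completing the Lower Bound}\label{sec:finish}

\begin{proof}[Proof of the query lower bounds in Theorems~\ref{thm:learn}, \ref{thm:tight}, and~\ref{thm:small}]
Consider an algorithm that makes $q$ queries to an oracle which is either $P$ or $Q$.
An equivalence tester also receives a second oracle, which is always $P$.
Let $\mathsf T_P$ and $\mathsf T_Q$ be the joint laws, in the two cases, of the algorithm's random seed, the pair $(a,D)$, and all the answers.

An observer of this transcript can identify the case with probability at least $2/3$ under each law.
For a tester, the observer reads the verdict.
For learning or prediction, the observer evaluates the estimated probability of $a$ on the slate $\{a\}\cup D$, whose two possible true values differ by at least $4\eps$.
Hence $\dtv(\mathsf T_P,\mathsf T_Q)\ge1/3$, and Pinsker's inequality gives
\[
\KL(\mathsf T_P\,\|\,\mathsf T_Q)\ge2/9 .
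\]

The seed and $(a,D)$ have the same law in both cases.
By the chain rule, the left side is the sum, over the queries $T$ to the unknown oracle, of the expected value of $\KL(P_T\,\|\,Q_T)$.

If the algorithm is non-adaptive, then its slates are independent of $(a,D)$.
Lemma~\ref{lem:avg} bounds the sum by $q\,C_k\eps^2/n^{4k-2}$, and so $q=\Omega_k(n^{4k-2}/\eps^2)$.

If the algorithm is adaptive and its slates have size at most $\ell$, then Lemma~\ref{lem:fixed} bounds each term by $4g^2(\ell/n)^{4k-3}$.
So $q=\Omega_k\big((n/\ell)^{4k-3}/\eps^2\big)$.
\end{proof}

The last statement of Theorem~\ref{thm:small} is proved in Appendix~\ref{app:size}.

\appendix

\section{Slates of Size \texorpdfstring{$2k$}{2k} Are Necessary}\label{app:size}

We construct two $k$-mixtures that agree on all slates of size less than $2k$, but not on all slates of size $2k$.
The construction adapts the non-identifiability example of Zhao, Piech, and Xia~\cite{ZPX16}.

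Consider the partial fraction expansion
\[
\phi(r)=\frac{r(r-1)\cdots(r-2k+2)}{(r+1)(r+2)\cdots(r+2k)}=\sum_{c=1}^{2k}\alpha_c\,\frac c{r+c},
\qquad
\alpha_c=\frac1c\cdot\frac{\prod_{j=0}^{2k-2}(-c-j)}{\prod_{c'\in[2k]\setminus\{c\}}(c'-c)} .
\]
The numerator of $\alpha_c$ is negative, and its denominator has sign $(-1)^{c-1}$.
So $\alpha_c$ is positive for even $c$ and negative for odd $c$.
Also, $\sum_c\alpha_c=\phi(0)=0$.
Let $\alpha=\sum_{c\text{ even}}\alpha_c$.

Let component $c$ give weight $c$ to item $1$ and weight $1$ to every other item, and let its mixing weight be $|\alpha_c|/\alpha$.
The even components form a $k$-mixture $P$, and the odd components form a $k$-mixture $Q$.
Both are uniform on slates that omit item $1$.
On a slate $T$ consisting of item $1$ and $r$ other items, both treat those $r$ items symmetrically, and
\[
P_T(1)-Q_T(1)=\phi(r)/\alpha .
\]
This vanishes for $0\le r\le2k-2$, so $P_T=Q_T$ whenever $|T|<2k$.
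For $r=2k-1$ it equals a positive number $\Delta_k$ that depends only on $k$.
An algorithm restricted to slates of size less than $2k$ therefore behaves identically on $P$ and $Q$.
It cannot solve any of the three tasks when $\eps<\Delta_k/2$, which completes the proof of Theorem~\ref{thm:small}.

\end{document}
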